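# A short proof of the bilinear restriction theorem in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the sharp bilinear restriction theorem of Bak, Lee and Lee for surfaces of arbitrary codimension. It consists of a $TT^*$ argument, one linear change of variables, and Hörmander's $L^2$ bound for nondegenerate oscillatory integrals. It uses no wave packets, incidence counting, induction on scales or $\varepsilon$-removal. The proof needs a weaker hypothesis than the original, and a short addition gives the endpoint.

## 1. Introduction

Let $S_1,S_2\subset\mathbb R^d$ be compact sets, for example closed cubes. Let $\Phi=(\varphi_1,\dots,\varphi_k)$ be a smooth $\mathbb R^k$-valued function, which we may assume is defined on all of $\mathbb R^d$. Write $e(r)=e^{2\pi i r}$ and
$$
Ef(x,t)=\int e\big(x\cdot\xi+t\cdot\Phi(\xi)\big)f(\xi)\,d\xi,\qquad (x,t)\in\mathbb R^d\times\mathbb R^k .
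$$
Throughout, $f$ is supported in $S_1$ and $g$ in $S_2$. We study the estimate
$$
\|Ef\,Eg\|_{L^q(\mathbb R^{d+k})}\lesssim\|f\|_p\|g\|_p. \tag{1}
$$
Implicit constants may depend on $\Phi$, $S_1$, $S_2$ and the exponents.

Define the $k\times d$ matrix $D$ and the $d\times d$ matrix $H_t$ by
$$
D(\xi,\eta)=\Phi'(\eta)-\Phi'(\xi),\qquad H_t(\xi)=\sum_{j=1}^k t_j\nabla^2\varphi_j(\xi).
$$
Our only hypothesis is that
$$
\det\begin{pmatrix}0&D(\xi,\eta)\\ D(\xi,\eta)^{\top}&H_t(\nu)\end{pmatrix}\ne0
\quad\text{for }\xi\in S_1,\ \eta\in S_2,\ \nu\in\{\xi,\eta\},\ |t|=1. \tag{M}
$$
A vector $(\alpha,w)$ lies in the kernel of this matrix exactly when $Dw=0$ and $H_tw=-D^\top\alpha$. So (M) says that $D$ has rank $k$ and that the quadratic form $H_t(\nu)$ is nondegenerate on $\ker D$. In particular $k\le d$, the condition extends to all $t\neq0$, and it is symmetric in $S_1$ and $S_2$.

Put
$$
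s=\frac{2k}{d+k},\qquad q_0=1+s=\frac{d+3k}{d+k}.
$$

**Theorem 1.** *Assume* (M). *Then* (1) *holds whenever $q>q_0$ and $\frac1p+\frac{q_0}{2q}<1$.*

Bak, Lee and Lee [1, Theorem 1.1] proved this conclusion under the two assumptions
$$
\det H_t(\nu)\ne0,\qquad \det\big(D\,H_t(\nu)^{-1}D^\top\big)\ne0 .
$$
When $H_t(\nu)$ is invertible, the determinant in (M) is $(-1)^k$ times the product of these two determinants. Thus Theorem 1 contains their theorem at full strength.

The same method gives a weighted inequality and the endpoint.

**Theorem 2.** *Assume* (M). *Then*
$$
\big\|\,|Eg|^{s}\,Ef\,\big\|_2\lesssim\|g\|_2^{s}\,\|f\|_2, \tag{2}
$$
*and* (1) *holds whenever $q\ge q_0$ and $\frac1p+\frac{q_0}{2q}\le1$.*

When $S_1,S_2$ are cubes and $p=2$, the condition $q\ge q_0$ is necessary [1, Section 1].

### Previous work

For $k=1$, the range $q>q_0$ is due to Wolff [13] for the cone and to Tao [10] for the paraboloid. S. Lee [7] and Vargas [12] treated curvatures of different signs. Bejenaru [2] and Candy [3] gave versions for general hypersurfaces and general phases. The endpoint $q=q_0$ was proved for the cone by Tao [9]. For the elliptic paraboloid it is obtained in the preprints of J. Lee [6] and Yang [14].

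All these proofs use wave packets and induction on scales. A preprint of Tacy [15] takes a different approach to multilinear estimates for hypersurfaces. It uses tensor powers and trace estimates, and its bounds have an $\varepsilon$-loss.

For general $k$, the only earlier proof I know is that of [1], which follows Wolff and Tao. It uses a wave packet decomposition, dyadic pigeonholing, induction on scales, an incidence bound for plates, and $\varepsilon$-removal. Under (M) alone, [1] proves the range $q\ge2$ (Proposition 1.3). It also proves an estimate at $q_0$ on cubes of side $R$, with a loss $R^\varepsilon$ (Theorem 1.2).

### What is new

The main contribution is the proof. We estimate $Ef$ in $L^2$ on a level set of $Eg$:
$$
\int_{\{|Eg|>\lambda\}}|Ef|^2\lesssim\lambda^{-2s}\,\|f\|_2^2\qquad(\lambda>0,\ \|g\|_2=1). \tag{3}
$$
Theorem 1 follows from (3) and its symmetric counterpart by Cauchy–Schwarz.

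To prove (3) we use $TT^*$, which produces a form containing two copies of $g$. We pair each copy with the *other* test function. The form then becomes a nondegenerate oscillatory integral on $\mathbb R^{k+d}$, and its mixed Hessian is essentially the matrix in (M).

No restriction theorem and no lemma of [1] is used. The one tool, Hörmander's bound, is proved below in a few lines. The proof of Theorem 1 ends in Section 4, and Section 5 is needed only for Theorem 2.

As by-products, we remove the hypothesis $\det H_t\neq0$ from the global theorem of [1], and we obtain the endpoint. To my knowledge, (2) is new for $k<d$, and the endpoint is new in this generality, in particular for $2\le k<d$.

Several ingredients come from earlier work. The dyadic decomposition of $TT^*$ is that of Tomas [11]. The exchange of the two copies of $g$ was suggested by the weighted Cauchy–Schwarz step in Tao's wave table argument [9]. The matrix in (M) already appears as the nondegeneracy condition of an oscillatory integral in [1, Section 2], where it is used for $q\ge2$. The summation in Section 5 is in the spirit of Keel and Tao [5].

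## 2. Preliminaries

**Lemma 3** (Hörmander [4]; see also [8, Chapter IX, §1]). *Let $\Psi\in C^\infty(\mathbb R^N\times\mathbb R^N)$ be real and let $A\in C_c^\infty(\mathbb R^N\times\mathbb R^N)$. Suppose that $|\det\partial_y\partial_{y'}\Psi|\ge c>0$ on $\operatorname{supp}A$. Then for all $R>0$,*
$$
\Big|\iint e\big(R\Psi(y,y')\big)A(y,y')\,h_1(y)\overline{h_2(y')}\,dy\,dy'\Big|\le CR^{-N/2}\|h_1\|_2\|h_2\|_2 .
$$
*The constant depends only on $N$, $c$, a ball containing $\operatorname{supp}A$, and bounds for finitely many derivatives of $A$ and $\Psi$ on the double of that ball.*

*Proof.* By a partition of unity, we may assume that $A$ is supported in a product of two small balls on which $\partial_y\partial_{y'}\Psi$ is close to a fixed invertible matrix. There the $y$-gradient of $\Psi(y,y')-\Psi(y,y'')$ has length $\gtrsim|y'-y''|$, and all its $y$-derivatives are $O(|y'-y''|)$.

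Let $W$ be the operator with kernel $e(R\Psi)A$. Integration by parts in $y$ bounds the kernel of $W^*W$ by $C(1+R|y'-y''|)^{-N-1}$. Young's inequality gives $\|W^*W\|\lesssim R^{-N}$. ∎

We make three routine reductions.

**Reduction to $p=2$.** Suppose (1) holds for the pair $(2,q_1)$. Bilinear interpolation with the trivial bound $L^1\times L^1\to L^\infty$ gives (1) for $q\ge q_1$ and $\frac1p+\frac{q_1}{2q}=1$. Hölder's inequality on $S_1$ and $S_2$ extends this to $\frac1p+\frac{q_1}{2q}\le1$. So it suffices to take $p=2$, with $q>q_0$ in Theorem 1 and $q=q_0$ in Theorem 2.

**Localization.** By the triangle inequality we may cut $S_1$ and $S_2$ into finitely many small pieces. This applies to (2) as well, since $s\le1$.

By (M) and uniform continuity, we may therefore assume that there are $a,b\in C_c^\infty(\mathbb R^d)$ with values in $[0,1]$, such that $a=1$ on $S_1$, $b=1$ on $S_2$, and
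$$
\left|\det\begin{pmatrix}0&D(\xi,\eta')\\ D(\xi,\eta)^{\top}&H_t(\xi)\end{pmatrix}\right|\ge c>0 \tag{4}
$$
for all $\xi\in\operatorname{supp}a$, all $\eta,\eta'\in\operatorname{supp}b$ and all $\frac12\le|t|\le2$. We may assume that the same holds with $a$ and $b$ exchanged.

**The case $k=d$.** Here $s=1$ and $q_0=2$. The map $(\xi,\eta)\mapsto(\xi+\eta,\Phi(\xi)+\Phi(\eta))$ has Jacobian $\det D(\xi,\eta)\ne0$. It is therefore a diffeomorphism near $S_1\times S_2$ once the pieces are small. Changing variables and applying Plancherel's theorem gives $\|Ef\,Eg\|_2\lesssim\|f\|_2\|g\|_2$. This proves both theorems when $k=d$.

From now on, $k<d$.

## 3. The main lemma

Fix $g$ with $\|g\|_2=1$ and put $v=Eg$. Define $Th=E(ah)$ for $h\in L^2(\mathbb R^d)$, so that $Tf=Ef$.

A *test function* is a bounded measurable function on $\mathbb R^d\times\mathbb R^k$ with bounded support. For a test function $F$, let $\widehat F(\xi,t)$ denote its Fourier transform in $x$ alone. Then
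$$
T^*F(\xi)=a(\xi)\int e\big(-t\cdot\Phi(\xi)\big)\widehat F(\xi,t)\,dt .
$$

Choose a smooth $\beta\ge0$ on $\mathbb R^k$, supported in $\{\frac12\le|t|\le2\}$, with $\sum_{R\in2^{\mathbb Z}}\beta(t/R)=1$ for $t\ne0$. For test functions $F$ and $G$ we have
$$
\langle T^*F,T^*G\rangle=\sum_{R\in2^{\mathbb Z}}B_R(F,G), \tag{5}
$$
where
$$
B_R(F,G)=\iiint\beta\Big(\frac{t'-t}{R}\Big)a(\xi)^2\,e\big((t'-t)\cdot\Phi(\xi)\big)\,\widehat F(\xi,t)\,\overline{\widehat G(\xi,t')}\,d\xi\,dt\,dt' .
$$
The sum and the integrals, here and in the next proof, converge absolutely.

**Lemma 4.** *For all test functions $F,G$ and all $R>0$,*
$$
|B_R(F,G)|\lesssim R^{k}\,\|F\|_2\|G\|_2, \tag{6}
$$
$$
|B_R(\bar vF,\bar vG)|\lesssim R^{-(d-k)/2}\,\|F\|_2\|G\|_2. \tag{7}
$$

*Proof.* By Cauchy–Schwarz in $\xi$ and Plancherel's theorem,
$$
|B_R(F,G)|\le\iint_{|t-t'|\le2R}\|F(\cdot,t)\|_2\,\|G(\cdot,t')\|_2\,dt\,dt'.
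$$
Young's inequality now gives (6). We prove (7) in two steps.

*Step 1: exchange the two copies of $g$.* By the definition of $v$,
$$
\widehat{\bar vF}(\xi,t)=\int e\big(-t\cdot\Phi(\eta')\big)\,\widehat F(\xi+\eta',t)\,\overline{g(\eta')}\,d\eta',
$$
$$
\overline{\widehat{\bar vG}(\xi,t')}=\int e\big(t'\cdot\Phi(\eta)\big)\,\overline{\widehat G(\xi+\eta,t')}\,g(\eta)\,d\eta .
$$
Insert these formulas into $B_R(\bar vF,\bar vG)$, and replace the variable $\xi$ by
$$
\sigma=\xi+\eta+\eta'.
$$
Then $\xi+\eta'=\sigma-\eta$ and $\xi+\eta=\sigma-\eta'$. So we can group $\widehat F$ with the copy of $g$ that came with $G$, and conversely. Set
$$
F_\sigma(t,\eta)=\widehat F(\sigma-\eta,t)\,g(\eta),\qquad
G_\sigma(t',\eta')=\widehat G(\sigma-\eta',t')\,g(\eta').
$$
Plancherel's theorem and $\|g\|_2=1$ give
$$
\int\|F_\sigma\|_2^2\,d\sigma=\|F\|_2^2,\qquad\int\|G_\sigma\|_2^2\,d\sigma=\|G\|_2^2. \tag{8}
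$$

Write $y=(t,\eta)$ and $y'=(t',\eta')$. Since $g=bg$, we obtain
$$
B_R(\bar vF,\bar vG)=\int\Big(\iint K_\sigma(y,y')\,F_\sigma(y)\,\overline{G_\sigma(y')}\,dy\,dy'\Big)d\sigma,
$$
where
$$
K_\sigma(y,y')=e\big(\Psi_\sigma(y,y')\big)\,\beta\Big(\frac{t'-t}{R}\Big)\,a(\sigma-\eta-\eta')^2\,b(\eta)\,b(\eta'),
$$
$$
\Psi_\sigma(y,y')=(t'-t)\cdot\Phi(\sigma-\eta-\eta')-t\cdot\Phi(\eta')+t'\cdot\Phi(\eta).
$$
Let $\|K_\sigma\|$ be the norm of the operator on $L^2(\mathbb R^{k+d})$ with kernel $K_\sigma$. By (8) and Cauchy–Schwarz in $\sigma$, it suffices to prove
$$
\|K_\sigma\|\lesssim R^k\,R^{-(d+k)/2}\quad\text{uniformly in }\sigma. \tag{9}
$$

*Step 2: apply Hörmander's bound.* The phase is linear in $(t,t')$. Dilating $t$ and $t'$ by $R$ therefore shows that $\|K_\sigma\|$ is $R^k$ times the norm of the operator with kernel $e(R\Psi_\sigma)A_\sigma$, where
$$
A_\sigma(y,y')=\beta(t'-t)\,a(\sigma-\eta-\eta')^2\,b(\eta)\,b(\eta').
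$$
With $\xi=\sigma-\eta-\eta'$, we compute
$$
\nabla_t\Psi_\sigma=-\Phi(\xi)-\Phi(\eta'),\qquad
\nabla_\eta\Psi_\sigma=-\Phi'(\xi)^\top(t'-t)+\Phi'(\eta)^\top t'.
$$
Differentiating these in $t'$ and $\eta'$ gives
$$
\partial_y\partial_{y'}\Psi_\sigma=
\begin{pmatrix}0&-D(\xi,\eta')\\ D(\xi,\eta)^\top&H_{t'-t}(\xi)\end{pmatrix}.
$$
By (4), the determinant has absolute value at least $c$ on $\operatorname{supp}A_\sigma$. Also, $A_\sigma$ vanishes unless $\sigma$ lies in a fixed compact set.

It remains only to deal with the fact that $A_\sigma$ is not compactly supported in $t+t'$. Test the kernel against $h_1(y)\overline{h_2(y')}$. For $\ell\in\mathbb Z^k$, consider the part of the integral where $t\in\ell+[0,1)^k$. On this part, $t'\in\ell+[-2,3]^k$.

Translate both $t$ and $t'$ by $\ell$. This leaves $A_\sigma$ unchanged and adds $\ell\cdot\Phi(\eta)-\ell\cdot\Phi(\eta')$ to $\Psi_\sigma$. The two resulting unimodular factors can be absorbed into $h_1$ and $h_2$. We may now multiply $A_\sigma$ by a fixed smooth cutoff in $t$ that equals $1$ on $[0,1]^k$. Lemma 3, with $N=d+k$, bounds this part by
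$$
CR^{-(d+k)/2}\,\|h_1\|_{L^2(t\in\ell+[0,1)^k)}\,\|h_2\|_{L^2(t'\in\ell+[-2,3]^k)},
$$
with $C$ independent of $\sigma$ and $\ell$. Summing in $\ell$ by Cauchy–Schwarz proves (9), and hence (7). ∎

## 4. Proof of Theorem 1

Let $\lambda>0$, and let $F$ be a test function vanishing outside $\{|v|>\lambda\}$. Then $F=\bar vF_0$ for a test function $F_0$ with $\|F_0\|_2\le\lambda^{-1}\|F\|_2$. By (5), (6) and (7),
$$
\|T^*F\|_2^2\lesssim\sum_{R\in2^{\mathbb Z}}\min\big(R^k,\ \lambda^{-2}R^{-(d-k)/2}\big)\,\|F\|_2^2\lesssim\lambda^{-2s}\|F\|_2^2. \tag{10}
$$
Indeed, the two geometric series meet at $R=\lambda^{-4/(d+k)}$, where $R^k=\lambda^{-2s}$. By duality, (10) gives the level set estimate (3).

Now let $\|f\|_2=1$ and $u=Ef$. We have $|v|\le C_0:=|S_2|^{1/2}$ everywhere. So for every $r>s$, (3) gives
$$
\int|u|^2|v|^{2r}=2r\int_0^{C_0}\lambda^{2r-1}\Big(\int_{\{|v|>\lambda\}}|u|^2\Big)d\lambda
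\lesssim\int_0^{C_0}\lambda^{2(r-s)-1}\,d\lambda\lesssim1 .
$$
By symmetry, $\int|v|^2|u|^{2r}\lesssim1$ as well. Cauchy–Schwarz yields
$$
\int|uv|^{1+r}\le\big\|\,|v|^ru\,\big\|_2\,\big\|\,|u|^rv\,\big\|_2\lesssim1. \tag{11}
$$
This is (1) for $p=2$ and every $q=1+r>q_0$. By the reductions of Section 2, Theorem 1 is proved. ∎

## 5. The endpoint: proof of Theorem 2

It suffices to prove (2), since (11) then holds with $r=s$. We keep the notation of Section 3 and show that different level sets of $v$ contribute almost orthogonally.

**A third bound for $B_R$.** If $F$ vanishes outside $\{|v|>\lambda\}$ and $G$ is any test function, then
$$
|B_R(F,G)|\lesssim\lambda^{-s}R^{k/2}\,\|F\|_2\|G\|_2. \tag{12}
$$
To see this, use Fourier inversion to write $\beta(t/R)=\int w_R(\tau)e(t\cdot\tau)\,d\tau$. Here $w_R$ is a Schwartz function with $\|w_R\|_2=R^{k/2}\|\beta\|_2$. Put $F^\tau=e(-t\cdot\tau)F$ and $G^\tau=e(-t\cdot\tau)G$. Then
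$$
B_R(F,G)=\int w_R(\tau)\,\langle T^*F^\tau,T^*G^\tau\rangle\,d\tau .
$$
By (10), $\|T^*F^\tau\|_2\lesssim\lambda^{-s}\|F\|_2$ for every $\tau$. Moreover, $T^*G^\tau(\xi)$ is $a(\xi)$ times the full Fourier transform of $G$ at $(\xi,\Phi(\xi)+\tau)$. Hence $\int\|T^*G^\tau\|_2^2\,d\tau\le\|G\|_2^2$ by Plancherel's theorem. Cauchy–Schwarz in $\tau$ gives (12).

**Almost orthogonality.** For $m\in\mathbb Z$, let
$$
Y_m=\big\{2^{-m}<|v|^{4/(d+k)}\le2^{1-m}\big\}.
$$
On $Y_m$ we have $|v|>2^{-m(d+k)/4}$ and $|v|^s\sim2^{-mk/2}$.

Let $m\le n$. Let $F$ and $G$ be test functions of $L^2$ norm one, vanishing outside $Y_m$ and $Y_n$ respectively. For $R=2^j$, (12) and (7) give
$$
\begin{aligned}
|B_R(F,G)|&\lesssim\min\Big(2^{(m+j)k/2},\ 2^{(m+n)(d+k)/4-j(d-k)/2}\Big)\\
&=2^{(m+n)k/2}\min\Big(2^{(j-n)k/2},\ 2^{(m+n-2j)(d-k)/4}\Big).
\end{aligned}
$$
Use the first term for $j\le(m+3n)/4$ and the second for larger $j$. The two geometric series sum to $O(2^{-(n-m)k/8})$ and $O(2^{-(n-m)(d-k)/8})$. Since $k\ge1$ and $d-k\ge1$, (5) gives
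$$
|\langle T^*F,T^*G\rangle|\lesssim2^{(m+n)k/2}\,2^{-|m-n|/8}. \tag{13}
$$
By conjugate symmetry, (13) also holds for $m>n$.

**Summation.** Let $F$ be any test function. The series $|v|^sF=\sum_m\mathbf 1_{Y_m}|v|^sF$ converges in $L^1$, and $T^*$ is bounded from $L^1$ to $L^2$. The $m$-th term has $L^2$ norm $\lesssim2^{-mk/2}\|F\|_{L^2(Y_m)}$. So (13) and Young's inequality on $\mathbb Z$ give
$$
\big\|T^*(|v|^sF)\big\|_2^2\lesssim\sum_{m,n}2^{-|m-n|/8}\,\|F\|_{L^2(Y_m)}\|F\|_{L^2(Y_n)}\lesssim\|F\|_2^2 .
$$
By duality, $\||v|^sTf\|_2\lesssim\|f\|_2$. This is (2) for $\|g\|_2=1$, and the general case follows by homogeneity. ∎

**Remark.** For $\Phi(\xi)=|\xi|^2$, condition (M) holds whenever $S_1$ and $S_2$ are disjoint. For $\Phi(\xi)=|\xi|$, it holds whenever $S_1$ and $S_2$ avoid the origin and have disjoint sets of directions. Indeed, $H_t(\nu)$ is then semidefinite with kernel $\mathbb R\nu$, and $D(\xi,\eta)\nu\neq0$ for $\nu\in\{\xi,\eta\}$. So the argument also proves the unit-frequency bilinear theorems of Wolff and Tao for the cone and the paraboloid, with their endpoints.

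## References

1. J.-G. Bak, J. Lee and S. Lee, *Bilinear restriction estimates for surfaces of codimension bigger than 1*, Anal. PDE 10 (2017), 1961–1985; arXiv:1710.07537.
2. I. Bejenaru, *Optimal bilinear restriction estimates for general hypersurfaces and the role of the shape operator*, arXiv:1601.01000.
3. T. Candy, *Multi-scale bilinear restriction estimates for general phases*, arXiv:1707.08944.
4. L. Hörmander, *Oscillatory integrals and multipliers on $FL^p$*, Ark. Mat. 11 (1973), 1–11.
5. M. Keel and T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998), 955–980.
6. J. Lee, *An endpoint estimate of the bilinear paraboloid restriction operator*, arXiv:2106.15619.
7. S. Lee, *Bilinear restriction estimates for surfaces with curvatures of different signs*, Trans. Amer. Math. Soc. 358 (2006), 3511–3533.
8. E. M. Stein, *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals*, Princeton University Press, 1993.
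9. T. Tao, *Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates*, Math. Z. 238 (2001), 215–268.
10. T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003), 1359–1384.
11. P. A. Tomas, *A restriction theorem for the Fourier transform*, Bull. Amer. Math. Soc. 81 (1975), 477–478.
12. A. Vargas, *Restriction theorems for a surface with negative curvature*, Math. Z. 249 (2005), 97–111.
13. T. Wolff, *A sharp bilinear cone restriction estimate*, Ann. of Math. 153 (2001), 661–698.
14. J. U. Yang, *An endline bilinear restriction estimate for paraboloids*, arXiv:2202.13905.
15. M. Tacy, *The principle of simultaneous saturation: Application to the $k$-linear restriction/extension problem*, arXiv:2501.18655.
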